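\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.35cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\bbC{\mathbb{C}}
\def\bbM{\mathbb{M}}
\def\QFT{\mathfrak{A}}
\def\cA{\mathcal{A}}
\def\dd{\mathrm{d}}
\def\supp{\mathrm{supp}\,}
\def\dist{\mathrm{dist}}
\def\bx{\mathbf{x}}
\def\ba{\mathbf{a}}
\def\sG{\mathsf{G}}
\def\sF{\mathsf{F}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\title{Topological charges and a spin bound for locally covariant free fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
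We study which free fields on four-dimensional Minkowski spacetime can be part of a locally
covariant quantum field theory. We prove that no such theory contains the massless field of
helicity $\pm s$ with $s\geq 3/2$. No field equation, Lagrangian, stress-energy tensor or state is
assumed on curved spacetimes. The obstruction comes from topological charges carried by two linked
loops: local covariance allows one charge to be translated while the other is kept fixed, and for
$s\geq 3/2$ this changes their commutator. In particular, there are Haag-Kastler nets without any
locally covariant extension. For massive fields of spin $s\geq 3/2$ we reach the same conclusion for
theories of positive energy whose response to a metric perturbation is governed by a stress-energy
tensor, and we show that it fails without some additional hypothesis. All fields with $s\leq 1$ are
known to have locally covariant extensions.
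\end{abstract}


\section{\label{sec:intro}Introduction}

Following Brunetti, Fredenhagen and Verch \cite{BFV}, a quantum field theory on curved spacetimes
is a functor which assigns an algebra to each globally hyperbolic spacetime, subject to causality
and the time-slice axiom. Evaluating such a functor on the regions of Minkowski spacetime gives a
Haag-Kastler net. The nets of all free particles of spin or helicity at most one arise in this way,
see \cite{BFV,Verch,Sanders,BG,DL,BDS}. One is led to ask whether every net does, and first of all
whether this is so for the remaining free particles of finite spin.

The latter question is the model-independent form of the consistency problem for higher spin
fields, which goes back to Fierz and Pauli \cite{FP}. The known obstructions are of three kinds.
Firstly, particular field equations on non-trivial backgrounds become overdetermined or acausal
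\cite{Buchdahl,VZ,AD}. Within algebraic quantum field theory, Hack and Makedonski \cite{HM} have
excluded a large class of first order equations for spin $3/2$. Such results leave open the
possibility of other equations, further fields, or a dynamics which is not given by differential
equations. Secondly, massless particles of helicity greater than one admit no covariant
stress-energy tensor \cite{WW}. Benedetti, Casini and Mag\'an \cite{BCM1,BCM2} have traced this fact
back to generalized symmetries that are charged under the Poincar\'e group, and they argue that
such symmetries are incompatible with Noether currents. However, the axioms of \cite{BFV} do not
imply that a stress-energy tensor exists. Thirdly, there are perturbative arguments, based on time
advances in eikonal scattering, which constrain massive particles of higher spin coupled to
dynamical gravity \cite{CEMZ,BHJR,AKT}. To the best of our knowledge, it has remained open whether
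any free field of spin greater than one is excluded by local covariance itself.

We settle this problem for massless fields, and for massive fields under a regularity hypothesis.
Our starting point is an idea of Benini, Dappiaggi and Schenkel \cite{BDS}, see also \cite{SDH}.
They pair the closed field strength of an Abelian connection with compactly supported forms and
obtain charge observables that depend only on homological data. The behaviour of these charges
under embeddings then obstructs one of the axioms, namely injectivity. We use charges of the same
type, attached to surfaces with boundary, to obstruct the existence of the functor altogether.

The paper is organized as follows: Section \ref{sec:prelim} collects the notions we need and
explains what it means for a theory to contain a free field. We only ask for a subsystem, so that
arbitrary further degrees of freedom are allowed.

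In Section \ref{sec:transport} we define topological charges in a general locally covariant
theory. We prove that their evolution through a curved spacetime depends only on the metric near
the set which carries them. It follows that one of two linked charges can be translated by an
automorphism which fixes the other one. This step uses nothing but functoriality and the time-slice
axiom.

In Section \ref{sec:massless} we apply this result to the fluxes of massless fields and exclude all
helicities $s\geq 3/2$. That these fluxes transform non-trivially under translations, and that this
is the relevant feature, is the insight of \cite{BCM1,BCM2}. What is new is that no Noether current,
Hilbert space or continuity assumption is required.

Massive fields have no such charges and need a different argument. In Section \ref{sec:positivity}
we introduce regular theories and derive from causality on curved spacetimes that their averaged
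null energy is positive in one-particle states. The strategy follows the physical argument of
\cite{HKT}, and it combines an analytic continuation of the type used by Borchers \cite{Borchers}
with the maximum principle as in \cite{MSS}.

In Section \ref{sec:massive} we show that this positivity is incompatible with Lorentz covariance
for $s\geq 3/2$. We emphasize that all our results concern free fields in four dimensions. They
make no claim about interacting particles of higher spin.


\section{\label{sec:prelim}Preliminaries}

\subsection{Spacetimes}
A {\bf spacetime} is a connected, oriented and time-oriented four-dimensional globally hyperbolic
Lorentzian manifold of signature $(-,+,+,+)$ with a spin structure. A morphism is an isometric
embedding with open and causally convex image which preserves both orientations, together with a
lift to the spin structures. It is {\bf Cauchy} if its image contains a Cauchy surface. A
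{\bf region} is a non-empty, connected, open and causally convex subset, and it is again a
spacetime. Minkowski spacetime is denoted by $\bbM=(\bbR^4,\eta)$, with coordinates $(t,\bx)$.

We call a Lorentzian metric $g$ on $\bbR^4$ {\bf admissible} if the level sets of $t$ are spacelike
Cauchy surfaces and $g=\eta$ for large $|t|$. The Gram-Schmidt procedure, applied to
$(\partial_1,\partial_2,\partial_3,\partial_t)$ in this order, yields an orthonormal frame and hence
a spin structure. We denote the resulting spacetime by $M_g$. All embeddings used below preserve
these frames and are equipped with the corresponding lifts.

\subsection{Locally covariant theories}
\begin{defi}\label{def:lcqft}
A {\bf locally covariant theory} is a covariant functor $\QFT$ from spacetimes to non-zero
$\mathbb{Z}_2$-graded unital $\ast$-algebras, with even unital $\ast$-homomorphisms as morphisms,
which has the following properties:
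\begin{itemize}
\item[(i)] Causality: if two morphisms into the same spacetime have causally disjoint images, then
the graded commutator $[\,\cdot\,,\cdot\,\}$ vanishes between the images of the two algebras.
\item[(ii)] Time-slice axiom: $\QFT$ maps Cauchy morphisms to isomorphisms.
\end{itemize}
\end{defi}
Injectivity of the homomorphisms is not required. We write $\cA:=\QFT(\bbM)$, and $\cA(O)$ for the
image of $\QFT(O)$ in $\cA$ if $O\subseteq\bbM$ is a region. The translation by $x$ induces an
automorphism $\alpha_x$ of $\cA$.

Let $g$ be admissible and let $M^-=\{t<t_-\}$ and $M^+=\{t>t_+\}$ be half-spaces on which $g=\eta$.
Their inclusions into $\bbM$ and into $M_g$ are Cauchy. Hence we obtain isomorphisms
$\mu_g^\pm:\cA\to\QFT(M_g)$ and the {\bf relative Cauchy evolution} \cite{BFV,FV}
\begin{equation}
\beta_g:=(\mu_g^+)^{-1}\circ\mu_g^-:\cA\to\cA~.
\end{equation}
If $P\supseteq M^\pm$ is a region of both $\bbM$ and $M_g$ on which $g=\eta$, then $M^\pm\to P$ is
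Cauchy and therefore
\begin{equation}\label{eqn:moller}
\mu_g^\pm\circ\QFT(P\to\bbM)=\QFT(P\to M_g)~.
\end{equation}
In particular, $\beta_g$ does not depend on the choice of $t_\pm$.

\subsection{Free fields}
For $m\geq0$ and $s\in\{0,\frac12,1,\dots\}$, let $\phi_{A_1\dots A_{2s}}$ be the totally symmetric
free spinor field of mass $m$ and spin $s$ \cite{Weinberg}, and let $\bar\phi_{A_1'\dots A'_{2s}}$
be its adjoint. For $m=0$ it describes the two helicities $\pm s$. It acts on the bosonic or
fermionic Fock space according to whether $2s$ is even or odd. For a compactly supported test
function $f$ we set $\Phi(f):=\phi(f)+\phi(f)^\ast$. The {\bf generators} of the field are the even
unitaries $e^{i\Phi(f)}$ in the bosonic case and the odd operators $\Phi(f)$ in the fermionic case.
We denote by $\mathcal{F}_{m,s}$ the $\ast$-algebra they generate.

\begin{defi}\label{def:contains}
A locally covariant theory {\bf contains the field $(m,s)$} if there is an even unital
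$\ast$-homomorphism $\mathcal{F}_{m,s}\to\cA$ which intertwines the translations and, for each
double cone $O$, maps the generators with $\supp f\subset O$ into $\cA(O)$.
\end{defi}
By a partition of unity the last property then holds for all regions $O$. We suppress the
homomorphism in the notation. Definition \ref{def:contains} is satisfied in particular if the
theory restricts on $\bbM$ to the net of the free field.


\section{\label{sec:transport}Transport of topological charges}
Let $\QFT$ be any locally covariant theory. The flux of a closed two-form through a surface
depends only on the boundary of the surface, and it can be localized in any region where this
boundary is homologically trivial. This motivates the following

\begin{defi}
Let $C\subset\bbM$ be compact. An element $Q\in\cA$ is a {\bf topological charge carried by $C$}
if $Q\in\cA(O)$ for every region $O\supset C$ with $H_1(O,\bbR)=\{0\}$.
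\end{defi}

We denote by $\underline{C}\subset\bbR^3$ the spatial projection of $C$ and fix $\tau>0$. A
{\bf shift} is a smooth map $N:\bbR^4\to\bbR^3$ with $|N|\leq1$ which vanishes unless
$\tau<t<2\tau$. It defines the metric
\begin{equation}
g_N:=-\dd t^2+|\dd\bx+N\,\dd t|^2~.
\end{equation}
The causal curves of $g_N$ satisfy $|\dd\bx/\dd t|\leq2$, so $g_N$ is admissible. We write
$\beta_N:=\beta_{g_N}$ and take $M^-=\{t<\tau\}$ and $M^+=\{t>2\tau\}$.

\begin{lem}\label{lem:patch}
Let $Q$ be carried by $C\subset\{|t|<\tau\}$. Let $S\subset\bbR^3$ be a closed ball or the
complement of an open ball, with $\dist(\underline{C},S)>8\tau$. If two shifts $N$ and $N'$ agree
outside $\bbR\times S$, then $\beta_N(Q)=\beta_{N'}(Q)$.
\end{lem}
\begin{proof}
Set $d(\bx):=\dist(\bx,S)$ and
\begin{equation}
V:=\big\{(t,\bx):d(\bx)>2\,|t-3\tau|\big\}~,\qquad V^\pm:=V\cap M^\pm~.
\end{equation}
Along a future directed causal curve of $\eta$, $g_N$ or $g_{N'}$, the function $d+2(t-3\tau)$ is
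non-decreasing and the function $d-2(t-3\tau)$ is non-increasing. The set $V$ is where both are
positive. Hence $V$ and $V^\pm$ are regions for all three metrics, and a causal curve through a
point of $V$ cannot leave $V$ on its way to the slice $t=3\tau$. The inclusion $V^+\to(V,g_N)$ is
therefore Cauchy. Moreover, $g_N=g_{N'}$ on $V$.

The region $V^-$ contains $C$. It is either homotopy equivalent to a two-sphere or convex, so
$H_1(V^-,\bbR)=\{0\}$ and $Q$ is the image of some $q^-\in\QFT(V^-)$. By the time-slice axiom there
is a unique $q^+\in\QFT(V^+)$ which has the same image as $q^-$ in $\QFT(V,g_N)$. Then $q^+$ and
$q^-$ also have the same image in $\QFT(M_{g_N})$. This says that $\beta_N(Q)$ is the image of $q^+$
in $\cA$. Since $(V,g_N)=(V,g_{N'})$, we obtain the same element $q^+$ for $N'$.
\end{proof}

\begin{propo}\label{propo:near}
Let $Q$ be carried by $C\subset\{|t|<\tau\}$. If two shifts $N$ and $N'$ agree at all points with
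$\dist(\bx,\underline{C})\leq10\tau$, then $\beta_N(Q)=\beta_{N'}(Q)$.
\end{propo}
\begin{proof}
Choose a finite partition of unity $\rho_0,\dots,\rho_r$ on $\bbR^3$ such that $\rho_0$ is supported
outside an open ball containing the closed $10\tau$-neighborhood of $\underline C$, and such that
each of the other functions is supported in a closed ball of diameter $\tau$. The convex
combinations
\[
N_l:=N+(\rho_0+\dots+\rho_l)\,(N'-N)~,\qquad l=-1,\dots,r~,
\]
are shifts, with $N_{-1}=N$ and $N_r=N'$. For each $l\geq0$, either $N_l=N_{l-1}$, or the two differ
only over a set $S$ as in Lemma \ref{lem:patch} whose distance from $\underline{C}$ is at least
$9\tau$. The claim follows by applying that lemma at each step.
\end{proof}

\begin{theo}\label{theo:transport}
Let $C,C'\subset\{|t|<\tau\}$ be compact with $\dist(\underline{C},\underline{C}')>20\tau$, and let
$\ba\in\bbR^3$ with $|\ba|\leq\tau/2$. Then there exists an automorphism $\beta$ of $\cA$ such that
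\begin{equation}
\beta(Q)=\alpha_\ba(Q)~,\qquad\beta(Q')=Q'~,
\end{equation}
for all topological charges $Q$ carried by $C$ and $Q'$ carried by $C'$.
\end{theo}
\begin{proof}
Let $\chi\in C^\infty(\bbR)$ vanish for $t\leq\tau$, be equal to one for $t\geq2\tau$, and satisfy
$|\chi'|\leq2/\tau$. Then $N_\ba:=-\chi'(t)\,\ba$ is a shift. The map
$\Lambda(t,\bx):=(t,\bx-\chi(t)\,\ba)$ is a frame preserving isometry from $M_{g_{N_\ba}}$ onto
$\bbM$. It is the identity on $M^-$ and the translation by $-\ba$ on $M^+$. Thus
$\QFT(\Lambda)\circ\mu^-=\mathrm{id}$ and $\QFT(\Lambda)\circ\mu^+=\alpha_{-\ba}$, which gives
$\beta_{N_\ba}=\alpha_\ba$.

Choose $\rho\in C_0^\infty(\bbR^3)$ with values in $[0,1]$ which is equal to one on the closed
$10\tau$-neighborhood of $\underline{C}$ and to zero on that of $\underline{C}'$. Let $\beta$ be the
relative Cauchy evolution of the shift $\rho\,N_\ba$. Proposition \ref{propo:near} yields
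$\beta(Q)=\beta_{N_\ba}(Q)=\alpha_\ba(Q)$ and $\beta(Q')=\beta_0(Q')=Q'$.
\end{proof}


\section{\label{sec:massless}Fluxes and the helicity bound}
In this section $m=0$. We use the complex linear coordinates $x^{00'}=t+x^3$, $x^{11'}=t-x^3$,
$x^{10'}=x^1+ix^2$, $x^{01'}=x^1-ix^2$, and we write $\partial_{AA'}=\partial/\partial x^{AA'}$. The
field equation states that $\partial_{BA'}\phi_{A_1\dots A_{2s}}$ is totally symmetric in its
unprimed indices. The graded commutator is
\begin{equation}\label{eqn:comm}
\big[\phi_{A_1\dots A_{2s}}(x),\bar\phi_{A'_1\dots A'_{2s}}(y)\big\}
=c_s\,\partial_{A_1A_1'}\cdots\partial_{A_{2s}A_{2s}'}\Delta_0(x-y)~,
\end{equation}
where $c_s\neq0$ and $\Delta_0$ is the causal propagator of the wave equation \cite{Weinberg}. We
introduce the two-forms
\begin{equation}
\Sigma^{AB}:=\epsilon_{A'B'}\,\dd x^{AA'}\wedge\dd x^{BB'}~,\qquad
\Sigma^{A'B'}:=\epsilon_{AB}\,\dd x^{AA'}\wedge\dd x^{BB'}~.
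\end{equation}
If $\chi_{AB}$ solves the field equation, then $\chi_{AB}\Sigma^{AB}$ is closed, because no
expression can be antisymmetric in three primed indices. Furthermore, contracting one index of a
solution with a constant spinor or with $x^{C0'}$ gives a solution with one index less. In the
second case the Leibniz rule produces the additional term $\phi_{A_1\dots A_{2s-1}B}\,\delta^{0'}_{A'}$,
which has the required symmetry. This is Penrose's spin lowering \cite[Section 6.4]{PR}. For
$s\geq3/2$ and $k:=2s-2\geq1$ it provides us with three closed operator-valued two-forms,
\begin{subequations}
\begin{align}
\sG&:=\phi_{AB0\dots0}\;\Sigma^{AB}~,\\
\widetilde{\sG}&:=x^{C0'}\,\phi_{ABC0\dots0}\;\Sigma^{AB}~,\\
\sG'&:=x^{0C_1'}\cdots x^{0C_k'}\,\bar\phi_{A'B'C_1'\dots C_k'}\;\Sigma^{A'B'}~.
\end{align}
\end{subequations}

\begin{lem}\label{lem:flux}
Let $\mathsf{H}$ be a closed two-form which is linear in the field and has polynomial coefficients.
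Let $j\in\Omega^3_0(\bbM)$ be closed and set $Q_{\mathsf H}(j):=\int\omega\wedge\mathsf{H}$, where
$\omega\in\Omega^2_0(\bbM)$ satisfies $\dd\omega=j$.
\begin{itemize}
\item[a)] $Q_{\mathsf H}(j)$ does not depend on $\omega$, and $\omega$ can be chosen with support in
any region $O\supset\supp j$ with $H_1(O,\bbR)=\{0\}$.
\item[b)] The graded commutator of $Q_{\mathsf H}(j)$ with the field vanishes on the causal
complement of $\supp j$.
\item[c)] Let $j'\in\Omega^3_0(\bbM)$ be closed and let $\mathsf{H}'$ be a second form as above. If
$j$ is translated continuously while its support remains causally disjoint from $\supp j'$, then
$[Q_{\mathsf H}(j),Q_{\mathsf H'}(j')\}$ does not change.
\end{itemize}
\end{lem}
\begin{proof}
Proof of a): By Poincar\'e duality, the compactly supported cohomology of $O$ in degree three is
isomorphic to $H_1(O,\bbR)$, so a primitive supported in $O$ exists. The compactly supported
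cohomology of $\bbR^4$ in degree two vanishes. Hence two primitives differ by $\dd\zeta$ with
$\zeta\in\Omega^1_0(\bbM)$, and $\int\dd\zeta\wedge\mathsf{H}=0$.

Proof of b): A point which is causally disjoint from $\supp j$ lies in the interior of a closed
double cone with the same property. The causal complement of this double cone is a region which is
homotopy equivalent to a two-sphere, so $\omega$ can be chosen with support in it.

Proof of c): The derivative of $j$ under translation along a vector $Y$ is $-\dd\iota_Yj$. Thus the
derivative of $Q_{\mathsf H}(j)$ is $-\int\iota_Yj\wedge\mathsf{H}$, which is localized in
$\supp j$. Now apply b) to $j'$.
\end{proof}

We fix two disjoint circles in $\bbR^3$ with linking number one, and closed two-forms $\hat\jmath$
and $\hat\jmath'$ which are Poincar\'e dual to them and are supported in disjoint tubular
neighborhoods. We choose $\tau$ so small that the two supports have distance greater than $20\tau$.
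With a function $\kappa\in C^\infty_0((-\tau,\tau))$ of integral one we set
\begin{equation}
j:=\kappa(t)\,\dd t\wedge\hat\jmath~,\qquad j':=\kappa(t)\,\dd t\wedge\hat\jmath'~,
\end{equation}
and we denote by $\omega$ and $\omega'$ compactly supported primitives of $j$ and $j'$.

\begin{lem}\label{lem:link}
$[Q_\sG(j),Q_{\sG'}(j')\}\neq0$.
\end{lem}
\begin{proof}
We reduce the computation to the Maxwell field. Define
\begin{equation}
\mathsf{f}_{A'B'}(y):=\int_x\omega(x)\wedge\Sigma^{AB}\,\partial_{AA'}\partial_{BB'}\Delta_0(x-y)~,
\qquad\sF:=\mathsf{f}_{A'B'}\,\Sigma^{A'B'}~.
\end{equation}
By (\ref{eqn:comm}) for $s=1$, the form $\sF$ is a non-zero multiple of the commutator of the flux
of $\phi_{AB}\Sigma^{AB}$ with $\bar\phi_{A'B'}\Sigma^{A'B'}$ in Maxwell theory. It is thus smooth
and closed, and by Lemma \ref{lem:flux} b) it vanishes near $\supp j'$.

The number $\int\omega'\wedge\sF$ is a non-zero multiple of the commutator of two Maxwell fluxes.
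By the argument of Lemma \ref{lem:flux} c), applied to time translations, we may evaluate both
fluxes at $t=0$. There the two fields are proportional to $\mathbf{E}\pm i\mathbf{B}$, and their
commutator is a non-zero multiple of $\epsilon_{abc}\,\partial_c\delta(\bx-\mathbf{y})$. Writing
$\hat\jmath=\dd\hat\omega$ with $\hat\omega\in\Omega^1_0(\bbR^3)$, we obtain a non-zero multiple of
the linking number $\int_{\bbR^3}\hat\omega\wedge\hat\jmath'$, as is well known \cite{BCRV}. Hence
$\int\omega'\wedge\sF\neq0$.

For general $s$, equation (\ref{eqn:comm}) gives
\begin{equation}
\big[Q_\sG(j),\bar\phi_{A'B'C_1'\dots C_k'}\big\}
=(-1)^k c_s\,\partial_{0C_1'}\cdots\partial_{0C_k'}\mathsf{f}_{A'B'}~.
\end{equation}
Let $E:=x^{0C'}\partial_{0C'}$. Contracting the $k$ derivatives with $x^{0C_1'}\cdots x^{0C_k'}$
produces the operator $E(E-1)\cdots(E-k+1)$. Each term of $\Sigma^{A'B'}$ contains exactly one
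factor $\dd x^{0C'}$, so the Lie derivative satisfies $L_E\Sigma^{A'B'}=\Sigma^{A'B'}$. Therefore
\begin{equation}
\big[Q_\sG(j),\sG'\big\}=(-1)^kc_s\,(L_E-1)(L_E-2)\cdots(L_E-k)\,\sF~.
\end{equation}
If a closed two-form $\Theta$ vanishes near $\supp j'$, then $L_E\Theta$ has the same two
properties and $\int\omega'\wedge L_E\Theta=-\int j'\wedge\iota_E\Theta=0$. It follows that
$[Q_\sG(j),Q_{\sG'}(j')\}=c_s\,k!\int\omega'\wedge\sF\neq0$.
\end{proof}

\begin{theo}\label{theo:massless}
For $s\geq3/2$, no locally covariant theory contains the field $(0,s)$.
\end{theo}
\begin{proof}
Assume that $\QFT$ contains this field and abbreviate $\widetilde{Q}:=Q_{\widetilde\sG}(j)$ and
$Q':=Q_{\sG'}(j')$. Decompose $\widetilde{Q}=\widetilde{Q}_1+i\widetilde{Q}_2$ and
$Q'=Q_1'+iQ_2'$ into Hermitian parts, each of which is of the form $\Phi(f)$. By Lemma
\ref{lem:flux} a), the generators associated with the real multiples of $\widetilde{Q}_r$ are
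topological charges carried by $\supp j$. Likewise, those associated with $Q'_{r'}$ are carried by
$\supp j'$.

Let $\ba=(0,0,a)$ with $0<a\leq\tau/2$, and let $\beta$ be the automorphism of Theorem
\ref{theo:transport}. In the fermionic case, the anticommutator of $\widetilde{Q}_r$ and $Q'_{r'}$
is a multiple of the unit, so it is fixed by $\beta$. In the bosonic case, the same holds for the
group commutator of $e^{i\lambda\widetilde{Q}_r}$ and $e^{iQ'_{r'}}$, for every $\lambda\in\bbR$. In
both cases we conclude that $[\alpha_\ba(\widetilde{Q}_r),Q'_{r'}\}=[\widetilde{Q}_r,Q'_{r'}\}$, and
by bilinearity
\begin{equation}\label{eqn:invariant}
\big[\alpha_\ba(\widetilde{Q}),Q'\big\}=\big[\widetilde{Q},Q'\big\}~.
\end{equation}
On the other hand, $\alpha_\ba(\phi(x))=\phi(x+\ba)$, while $\ba^{00'}=a$ and $\ba^{10'}=0$. If
$j_\ba$ denotes the translate of $j$, this implies
$\alpha_\ba(\widetilde{Q})=Q_{\widetilde\sG}(j_\ba)-a\,Q_\sG(j_\ba)$. By Lemma \ref{lem:flux} c),
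\begin{equation}
\big[\alpha_\ba(\widetilde{Q}),Q'\big\}=\big[\widetilde{Q},Q'\big\}-a\,\big[Q_\sG(j),Q'\big\}~.
\end{equation}
In view of Lemma \ref{lem:link}, this contradicts (\ref{eqn:invariant}).
\end{proof}

The massless scalar, Majorana and Maxwell fields have locally covariant extensions
\cite{BFV,Verch,Sanders,DL}, which in the bosonic cases we take in Weyl form. We thus obtain the
following
\begin{cor}
The massless free field of helicity $\pm s$ is contained in a locally covariant theory if and only
if $s\leq1$. In particular, the Haag-Kastler net of the free graviton is not the restriction to
$\bbM$ of any locally covariant theory.
\end{cor}

\begin{rem}
The causality property was not used, and the proof applies equally to the polynomial field algebra
in place of the Weyl algebra. Since $a$ can be taken arbitrarily small, it suffices that the theory
is defined on spacetimes which are arbitrarily $C^\infty$-close to $\bbM$ and on their regions.
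There is no conflict with the quantization of linearized gravity in \cite{FH}, which is defined only
on solutions of Einstein's equations.
\end{rem}


\section{\label{sec:positivity}Regular theories and positivity along light rays}
From now on $m>0$. In this case there is no purely algebraic obstruction, as the next remark shows.

\begin{rem}\label{rem:ghost}
For integer $s$, consider the Klein-Gordon equation for unconstrained symmetric tensors of rank
$s$. It is normally hyperbolic on every spacetime, so its Weyl algebras form a locally covariant
theory \cite{BG}. On $\bbM$, the projection of solutions onto their transverse and traceless part is
a polynomial in $\eta_{\mu\nu}-m^{-2}\partial_\mu\partial_\nu$, hence a differential operator. The
projected field is the free field of spin $s$. Thus the theory contains the field $(m,s)$, along
with fields of lower spin, some of which have commutators of the wrong sign.
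\end{rem}

We therefore require positive energy, together with the existence of the stress-energy tensor as
the derivative of the relative Cauchy evolution, which is how it is defined in \cite{BFV}.

\begin{defi}\label{def:regular}
A locally covariant theory contains the field $(m,s)$ {\bf regularly} if it contains this field and
$\cA$ has a representation by bounded operators with the following properties. The Hilbert space is
the tensor product of the Fock space of $\phi$, on which the field acts, with a space carrying a
positive energy representation of the Poincar\'e group and an invariant unit vector. Denoting by
$\Omega$ the product vacuum and by $H$ the total Hamiltonian, we demand:
\begin{itemize}
\item[(i)] There is a Hermitian, symmetric and Poincar\'e covariant Wightman field $T^{\mu\nu}$ with
vanishing vacuum expectation value, local relative to $\phi$, such that
$\int T^{0\mu}\,\dd^3\bx=P^\mu$ between one-particle states of $\phi$.
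\item[(ii)] For every compactly supported symmetric tensor $h$ and all small $\epsilon\geq0$, there
is a unitary $S_\epsilon$ such that $\beta_{\eta+\epsilon h}(A)=S_\epsilon AS_\epsilon^\ast$ and
\begin{equation}\label{eqn:expansion}
S_\epsilon\Psi=\Psi+\tfrac{i\epsilon}{2}\,T(h)\Psi+O(\epsilon^2)
\end{equation}
for $\Psi=\Omega$ and for each $\Psi=\bar\phi(f)\Omega$ with $f$ a Schwartz function.
\item[(iii)] The energy created from the vacuum is of second order, that is,
$\|H^{1/2}S_\epsilon\Omega\|+\|H^{1/2}S_\epsilon^\ast\Omega\|=O(\epsilon)$.
\end{itemize}
\end{defi}
No assumption is made on the form of $T^{\mu\nu}$ or on the higher orders in $\epsilon$. For linear
theories, (ii) and (iii) express that the Bogoliubov coefficients depend smoothly on $\epsilon$ and
that the amplitude for pair creation decreases rapidly at high momenta. We do not verify these
conditions for the standard models with $s\leq1$, as this is not needed below.

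We use the coordinates $u=t-x^1$, $v=t+x^1$, $x_\perp=(x^2,x^3)$ and the null vector
$n=\partial_v$. Translations act on one-particle states by $e^{i(p_-u+p_+v-k\cdot x_\perp)}$, where
$p_\pm>0$, $k\in\bbR^2$ and $4p_+p_-=|k|^2+m^2$. One-particle states are sections of a Hermitian
bundle over the mass hyperboloid with fibres $E_p=\mathrm{Sym}^{2s}\bbC^2$, on which $SL(2,\bbC)$
acts by the standard representation $D$. The boosts along $x^1$ and the null rotations fixing $n$
generate a group which acts simply transitively on the hyperboloid. Its action defines the
{\bf light-front trivialization}, in which the one-particle space is
\begin{equation}
L^2\big(\bbR\times\bbR^2,\dd y\,\dd^2k;\bbC^{2s+1}\big)~,\qquad p_+=e^y~.
\end{equation}
The boosts act by translating $y$, and the null rotations by translating $k$ at fixed $y$.

\begin{lem}\label{lem:formfactor}
The one-particle matrix elements of $T^{\mu\nu}(0)$ have a kernel $K^{\mu\nu}(p',p):E_p\to E_{p'}$
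whose entries in the light-front trivialization are polynomials in $k$, $k'$, $p_+^{\pm1/2}$ and
$(p_+')^{\pm1/2}$. For $p_+'=p_+$,
\begin{equation}\label{eqn:F}
n_\mu n_\nu K^{\mu\nu}(p',p)=p_+^2\,F(k'-k)~,
\end{equation}
where $F$ is a matrix-valued polynomial with $F(0)=c\,\mathbf{1}$ and $c>0$.
\end{lem}
\begin{proof}
We use the standard argument for the Borchers class of a free field, cf.~\cite{Epstein}. By
translation invariance,
$\langle\Omega,[[T^{\mu\nu}(0),\bar\phi(x)],\phi(x')\}\,\Omega\rangle$ is a tempered distribution in
$(x,x')$. It solves the Klein-Gordon equation in both variables and vanishes for spacelike $x$.
Since $[\bar\phi(x),\phi(x')\}$ is a multiple of the unit, the Jacobi identity shows that it also
vanishes for spacelike $x'$. Its Cauchy data at $x^0=x'^0=0$ are thus supported at the origin, so
its Fourier transform is a polynomial times the Fourier transforms of two causal propagators.

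The four terms of the double commutator have different signs of the two frequencies. Hence
$\langle\Omega,\phi(x')T^{\mu\nu}(0)\bar\phi(x)\Omega\rangle$ has a polynomial kernel on the mass
hyperboloid. The passage from spinor components to the light-front trivialization is given by a
triangular element of $SL(2,\bbC)$ whose entries are polynomials in $k$ and $p_+^{\pm1/2}$. This
proves the first claim. Covariance under the boosts and the null rotations gives (\ref{eqn:F}).
Finally, Definition \ref{def:regular} (i) says that $K^{0\mu}(p,p)=c\,p^0p^\mu\,\mathbf{1}$ with a
normalization constant $c>0$. By covariance this holds in all Lorentz frames, so that
$K^{\mu\nu}(p,p)=c\,p^\mu p^\nu\,\mathbf{1}$.
\end{proof}

Let $f\geq0$ be smooth and compactly supported in $\{0<u<\delta\}$ for some $\delta>0$, and set
$h:=f\,\dd u^2$. For $\epsilon\geq0$, every causal vector of $g_\epsilon:=\eta+\epsilon h$ is causal
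for $\eta$, and $g_\epsilon$ is admissible. We consider the wedges $W:=\{u<0<v\}$ and
$W_\delta':=\{u>\delta,\ v<0\}$.

\begin{lem}\label{lem:wedges}
For $\epsilon\geq0$, the algebras $\beta_{g_\epsilon}(\cA(W))$ and $\cA(W'_\delta)$ commute in the
graded sense.
\end{lem}
\begin{proof}
The sets $\{u<0\}\cup M^-$ and $\{u>\delta\}\cup M^+$ are regions of both $\bbM$ and
$M_{g_\epsilon}$, and on them $g_\epsilon=\eta$. By (\ref{eqn:moller}), the algebras
$\mu^-(\cA(W))$ and $\mu^+(\cA(W'_\delta))$ are the images of $\QFT(W)$ and $\QFT(W'_\delta)$ in
$\QFT(M_{g_\epsilon})$. The two wedges are causally disjoint for $\eta$ and hence for $g_\epsilon$.
The claim follows from causality after applying $(\mu^+)^{-1}$.
\end{proof}

We shall use the Bisognano-Wichmann theorem \cite{BW} for the free field in the following form. Let
$\Delta$ be the positive operator on the one-particle space whose unitary group consists of the
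boosts of $W$, normalized such that $(\Delta^{1/2}\psi)(y,k)=\psi(y+i\pi,k)$ on analytic vectors.
For every $\xi$ in the domain of $\Delta^{1/2}$ there is an operator $A=\Phi_1+i\Phi_2$ with
\begin{equation}\label{eqn:BW}
A\Omega=\xi~,\qquad\|A^\ast\Omega\|=\|\Delta^{1/2}\xi\|~.
\end{equation}
Here the $\Phi_r$ are self-adjoint Fock space field operators whose one-particle vectors are limits
of vectors $\Phi(f')\Omega$ with $\supp f'\subset W$. The same holds for the opposite wedge $-W$,
with $\Delta^{-1}$ in place of $\Delta$. Since $H$ dominates $m$ times the number operator, there is
a constant $C$ such that
\begin{equation}\label{eqn:number}
\|A^\ast\Psi\|\leq C\,\big(\|A\Omega\|+\|A^\ast\Omega\|\big)\,\|(1+H)^{1/2}\Psi\|~.
\end{equation}

\begin{propo}\label{propo:anec}
Let $\QFT$ contain the field $(m,s)$ regularly. Then, for all
$\varphi\in C_0^\infty(\bbR^2,\bbC^{2s+1})$ and $x_\perp\in\bbR^2$,
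\begin{equation}
\varrho(x_\perp):=\int\big\langle\varphi(k'),F(k'-k)\,\varphi(k)\big\rangle\,
e^{-i(k'-k)\cdot x_\perp}\,\dd^2k\,\dd^2k'\;\geq\;0~.
\end{equation}
\end{propo}
\begin{proof}
The function $\varrho$ is real because $T^{\mu\nu}$ is Hermitian. We normalize $\|\varphi\|=1$, fix
$h=f\,\dd u^2$ as above and set $\gamma(y):=(2/\pi)^{1/4}e^{-y^2}$. For $\lambda=re^{i\theta}$ with
$r\geq1$ and $|\theta|\leq\pi$ we define
\begin{equation}
\psi_\lambda(y,k):=\gamma(y-\log r-i\theta)\,\varphi(k)~.
\end{equation}
These vectors depend holomorphically on $\lambda$. They satisfy
$\ip{\psi_{\bar\lambda}}{\psi_\lambda}=1$ and $\|p_-^l\psi_\lambda\|=O(r^{-l})$ for all $l\geq0$.
Here and below, estimates are uniform in $\theta$, and $C$ denotes constants which are independent
of $\lambda$ and $\epsilon$.

Step 1: We introduce an analytic function. The vectors $\psi_{e^{i\theta}}$ are of the form
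$\bar\phi(f_\theta)\Omega$ for a bounded family of Schwartz functions $f_\theta$, and $\psi_\lambda$
arises from them by a boost. Schwartz seminorms grow polynomially in $r$ under these boosts. The
Banach-Steinhaus theorem, applied to the remainder in (\ref{eqn:expansion}) divided by
$\epsilon^2$, therefore provides an integer $\ell\geq1$ such that
\begin{equation}\label{eqn:remainder}
\big\|\big(S_\epsilon-1-\tfrac{i\epsilon}{2}T(h)\big)\psi_\lambda\big\|\leq C\epsilon^2r^\ell~.
\end{equation}
Let $\Pi(p_-)$ be the Taylor polynomial of degree $\ell-1$ of $e^{-i\delta p_-}$ and put
$\psi'_\lambda:=e^{i\delta p_-}\Pi(p_-)\psi_\lambda$. Taylor's formula gives
\begin{equation}\label{eqn:taylor}
\|\psi'_\lambda-\psi_\lambda\|\leq Cr^{-\ell}~,\qquad\|\Pi(-p_-)\psi_r\|\leq1+Cr^{-\ell}~.
\end{equation}
The function
\begin{equation}
G_\epsilon(\lambda):=\ip{\psi'_{\bar\lambda}}{S_\epsilon\psi_\lambda}
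\end{equation}
is bounded and continuous on $\mathcal{U}:=\{r\geq1,\ 0\leq\theta\leq\pi\}$, and it is holomorphic
in the interior.

Step 2: We claim that
\begin{equation}\label{eqn:boundary}
|G_\epsilon(\lambda)|\leq1+C\epsilon+Cr^{-\ell}\qquad\text{for }\theta\in\{0,\pi\}~.
\end{equation}
For $\theta=0$ this follows from unitarity and (\ref{eqn:taylor}). For $\theta=\pi$ we have
$\psi_\lambda=\Delta^{-1/2}\psi_r$ and $\psi_{\bar\lambda}=\Delta^{1/2}\psi_r$. By (\ref{eqn:BW})
there is an operator $A$ localized in $W$ with $A\Omega=\psi_\lambda$ and $\|A^\ast\Omega\|=1$.
Since $p_-$ is proportional to $e^{-y}$,
\[
\Delta^{-1/2}\,\Pi(p_-)\,\Delta^{1/2}\psi_r=\Pi(-p_-)\psi_r~.
\]
Apply (\ref{eqn:BW}) to the vector $\Pi(p_-)\psi_{\bar\lambda}$ and the wedge $-W$, and translate by
$\delta$ in the $u$-direction. This gives an operator $B$ localized in $W'_\delta$ with
$B\Omega=\psi'_{\bar\lambda}$ and $\|B^\ast\Omega\|\leq1+Cr^{-\ell}$.

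By Lemma \ref{lem:wedges} and continuity, the Hermitian parts of $S_\epsilon AS_\epsilon^\ast$ and
of $B$ anticommute in the fermionic case, and their unitary groups commute in the bosonic case. By
Definition \ref{def:regular} (iii), the vectors $\Omega$ and $S_\epsilon\Omega$ lie in the domains
of all these operators. Consequently
\begin{equation}
G_\epsilon(\lambda)=\ip{B\Omega}{(S_\epsilon AS_\epsilon^\ast)\,S_\epsilon\Omega}
=\pm\ip{S_\epsilon A^\ast S_\epsilon^\ast\Omega}{B^\ast S_\epsilon\Omega}~.
\end{equation}
Conditions (ii) and (iii) give $\|(1+H)^{1/2}(S_\epsilon^{\pm1}-1)\Omega\|\leq C\epsilon$. Since
$\|A\Omega\|$ and $\|B\Omega\|$ are bounded, (\ref{eqn:number}) yields
$|G_\epsilon(\lambda)|\leq(\|A^\ast\Omega\|+C\epsilon)(\|B^\ast\Omega\|+C\epsilon)$. This proves
(\ref{eqn:boundary}).

Step 3: We compute the term of first order in $\epsilon$. The operator $T(h)$ is a positive multiple
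of $\int f\,n_\mu n_\nu T^{\mu\nu}$. Its kernel is thus a positive multiple of
$n_\mu n_\nu K^{\mu\nu}(p',p)\,\hat f(p_-'-p_-,p_+'-p_+,k'-k)$, where $\hat f$ is the Fourier
transform of $f$. In the integral for $\ip{\psi'_{\bar\lambda}}{T(h)\psi_\lambda}$ we shift $y$ and
$y'$ by $\log r$. This multiplies $n_\mu n_\nu K^{\mu\nu}$ by $r^2$ and replaces $\hat f$ by
\[
\hat f\big(r^{-1}(p_-'-p_-),\,r(p_+'-p_+),\,k'-k\big)~.
\]
We then substitute $p_+'=p_++\nu/r$, so that $\dd y'=\dd\nu/(rp_+')$, and take the overall factor
$r$ out of the integral. By Lemma \ref{lem:formfactor}, the Gaussians control all powers of $p_+$
and $p'_+$ which occur, and $\hat f$ decreases rapidly in $\nu$. We may therefore let $r\to\infty$
by dominated convergence, uniformly in $\theta$. In the limit, the $\nu$-integral restricts $f$ to
$v=0$, and by (\ref{eqn:F}) the $y$-integral is
\[
\int\gamma(y-i\theta)^2\,e^y\,\dd y=e^{i\theta}\int\gamma(y)^2\,e^y\,\dd y~.
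\]
We obtain, with a constant $c'>0$,
\begin{equation}\label{eqn:X}
\tfrac12\ip{\psi'_{\bar\lambda}}{T(h)\psi_\lambda}=\lambda\,\big(X+o(1)\big)~,\qquad
X:=c'\int f(u,0,x_\perp)\,\varrho(x_\perp)\,\dd u\,\dd^2x_\perp~,
\end{equation}
as $r\to\infty$. Together with (\ref{eqn:remainder}) and (\ref{eqn:taylor}) this gives
\begin{equation}\label{eqn:G}
G_\epsilon(\lambda)=1+i\epsilon\lambda\,\big(X+o(1)\big)+O(r^{-\ell})+O(\epsilon^2r^\ell)~.
\end{equation}

Step 4: We apply the maximum principle. Set $r_\epsilon:=\epsilon^{-1/\ell}$ and
\begin{equation}
\Gamma_\epsilon(w):=\frac{G_\epsilon(r_\epsilon w)-1}{\epsilon\,r_\epsilon}~,\qquad w\in\mathcal{U}~.
\end{equation}
By (\ref{eqn:G}), $\Gamma_\epsilon(w)\to iXw$ as $\epsilon\to0$, uniformly on compact subsets of
$\mathcal{U}$. In particular $\mathrm{Re}\,\Gamma_\epsilon\leq|X|+o(1)$ on the half-circle $|w|=1$.
By (\ref{eqn:boundary}), $\mathrm{Re}\,\Gamma_\epsilon\leq C/r_\epsilon$ on the two real half-lines.
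Each $\Gamma_\epsilon$ is bounded, so the Phragm\'en-Lindel\"of principle shows that
$\mathrm{Re}\,\Gamma_\epsilon\leq|X|+o(1)$ on all of $\mathcal{U}$. In the limit we find
$-X\,\mathrm{Im}\,w\leq|X|$ for all $w\in\mathcal{U}$, which forces $X\geq0$. Since $f\geq0$ is
arbitrary, (\ref{eqn:X}) implies $\varrho\geq0$.
\end{proof}


\section{\label{sec:massive}The spin bound for massive fields}
For an extended particle, Proposition \ref{propo:anec} would merely state that its null energy has
a positive transverse profile. For a free field the function $F$ is a polynomial, and the
consequence is much stronger.

\begin{lem}\label{lem:constant}
Let $\QFT$ contain the field $(m,s)$ regularly. Then $F\equiv c\,\mathbf{1}$.
\end{lem}
\begin{proof}
Let $e\in\bbC^{2s+1}$ and $F_e:=\ip{e}{Fe}$. Take $\varphi=\hat\chi\,e$ with
$\hat\chi\in C_0^\infty(\bbR^2)$ and set $\chi(x_\perp):=\int\hat\chi(k)\,e^{ik\cdot x_\perp}\dd^2k$.
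Proposition \ref{propo:anec} then reads $F_e(i\partial)\,|\chi|^2\geq0$. Any finite jet at the origin
is realized by such a $\chi$. Hence any real finite jet with value one is realized by $|\chi|^2$. An
affine function which is non-negative on the space of these jets is constant. Therefore the
differential operator $F_e(i\partial)$ has order zero. By polarization $F$ is constant, and its
value is given by Lemma \ref{lem:formfactor}.
\end{proof}

It remains to compare this result for different null directions. The following argument is the
massive counterpart of the one in \cite{WW}. Constraints of this type are known as angular
conditions in light-front dynamics \cite{CJ}.

\begin{theo}\label{theo:massive}
For $m>0$ and $s\geq3/2$, no locally covariant theory contains the field $(m,s)$ regularly.
\end{theo}
\begin{proof}
Assume that $\QFT$ contains the field $(m,s)$ regularly. We show that $s\leq1$. Null rotations
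fixing $n$ act trivially on the spin indices in the light-front trivialization. Thus Lemma
\ref{lem:constant} says that, whenever $n\cdot p=n\cdot p'$,
\begin{equation}\label{eqn:angular}
n_\mu n_\nu K^{\mu\nu}(p',p)=c\,(n\cdot p)^2\,D(Z)~,
\end{equation}
where $Z\in SL(2,\bbC)$ is the unipotent element which fixes $n$ and maps $p$ to $p'$. By Lorentz
covariance, (\ref{eqn:angular}) holds for every future directed null vector $n$.

Choose $p=(p^0,0,0,-q)$ and $p'=(p^0,0,0,q)$ on the mass hyperboloid with $q\neq0$. For every
$\vartheta$, the null vector $n_\vartheta=(1,\cos\vartheta,\sin\vartheta,0)$ satisfies
$n_\vartheta\cdot p=n_\vartheta\cdot p'=-p^0$. The element $Z_0$ associated with $n_0$ fixes the
spinor $(1,1)$, and $Z_\vartheta$ is obtained from it by conjugation with the rotation about the
$x^3$-axis. Hence
\begin{equation}
Z_\vartheta=\begin{pmatrix}1+z&-z\,e^{-i\vartheta}\\ z\,e^{i\vartheta}&1-z\end{pmatrix}
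\end{equation}
for some $z\in\bbC$, and $z\neq0$ because $p\neq p'$. One of the corner entries of
$D(Z_\vartheta)=\mathrm{Sym}^{2s}Z_\vartheta$ is $z^{2s}e^{2is\vartheta}$. On the other hand, the
left hand side of (\ref{eqn:angular}) is quadratic in $n_\vartheta$, so it is a trigonometric
polynomial of degree at most two in $\vartheta$. This implies $2s\leq2$.
\end{proof}

\begin{rem}
By Remark \ref{rem:ghost}, the word `regularly' cannot be removed from Theorem \ref{theo:massive},
whereas Theorem \ref{theo:massless} needs no such qualification. Our results do not decide whether
the net of a single massive field with $s\geq3/2$, without any further degrees of freedom, has an
extension whose dependence on the metric is too singular for Definition \ref{def:regular}.
\end{rem}


\end{document}
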